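\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\n}{\mathbf n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Oreg}{\Omega_{\rm reg}}

\begin{document}
\title{Steady states of the hard-point gas driven by thermal walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ point particles of different masses that collide elastically on an interval. The two endpoints are thermal walls, which re-emit the outermost particles with Maxwellian velocities. Under a non-resonance condition on the masses we prove that, for every $N$ and any two wall temperatures, the gas has a unique steady state. This state is equivalent to Lebesgue measure, attracts the dynamics in total variation, and carries a strictly positive current from the hot wall to the cold one. The chain of wall hits converges exponentially fast. The condition holds for almost all masses. It also holds for alternating masses whose ratio is rational and different from one, transcendental, or the golden mean. The main difficulty is that the noise acts on two velocities only and must be carried to the others by a discontinuous dynamics without hyperbolicity.
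\end{abstract}

\section{Introduction}

A microscopic account of heat conduction starts from the steady state of a mechanical system placed between two reservoirs. When the temperatures differ there is in general no formula for this state, and its existence needs a proof. Such proofs are available for oscillator chains with Langevin baths \cite{EPR,CEHR}, for a gas with smooth repulsive forces in which every particle can reach the wall \cite{GKI}, for independent particles among thermostats \cite{KY}, and for special particle--disk systems \cite{Y}. For particles that interact through hard collisions little is known; see the discussions in \cite{BLR,Y}.

The simplest system of the last kind is the hard-point gas. Point particles move freely on an interval and collide elastically, and the endpoints are Maxwell walls. With equal masses this is an ideal gas. With alternating masses it has been a standard test of Fourier's law since \cite{Ca}, and its steady state has been the subject of extensive simulations and of a long controversy \cite{Dh,GHN,GNY,CP,CWCB}. These works take the existence and uniqueness of the steady state for granted. To our knowledge, neither has been proved for unequal masses and general $N$.

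We prove both, for every $N$ and arbitrary temperatures, provided the masses avoid an explicit countable family of algebraic relations. All the mass ratios $1.07, 1.10,\dots,3$ and the golden mean used in \cite{CWCB} are covered. We also obtain rates of convergence and strict positivity of the heat current.

As in \cite{KY}, we apply Harris' theorem to the chain of collisions with the reservoirs, with a potential that is exponential in the energy. Most of the work goes into the minorization condition. An interior particle never touches a wall, the dynamics is discontinuous at triple collisions, and we know of no explicit way to steer the gas. We therefore argue indirectly. If the noise fails to spread uniformly, then a compactified version of the chain is confined to flat leaves of lower dimension. Transversally to the leaves the dynamics is isometric. An entropy identity in the spirit of Ledrappier's invariance principle \cite{Le} then shows that the confinement also holds backward in time. This makes every velocity tangent to a leaf available, and elementary geometry produces a relation between the masses.

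Our constants come from compactness, so the results say nothing about the limit $N\to\infty$. We also leave open whether resonant masses always admit an absolutely continuous steady state.

Section \ref{s:set} defines the model, and Section \ref{s:res} contains the results and the plan of the proof. The potential is constructed in Section \ref{s:pot}. Section \ref{s:min} proves the minorization condition and the remaining statements.

\section{Settings}\label{s:set}

Fix $N\ge2$ and masses $m_1,\dots,m_N>0$. We give $\R^N$ the inner product $\ip hk=\sum m_ih_ik_i$. We write $e_i$ for the coordinate vectors, $\one=\sum e_i$, and $P_W$ for the orthogonal projection onto a subspace $W$. The configuration space is the simplex
$$\Delta=\{0\le x_1\le\dots\le x_N\le1\}.$$
Hard rods reduce to this case after their lengths are subtracted.

A collision of particles $i$ and $i+1$ applies to the velocity the orthogonal reflection $s_i$ in the hyperplane $\{x_i=x_{i+1}\}$. It changes two coordinates:
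\begin{equation}\label{e:coll}
\begin{aligned}
(s_ih)_i&=h_i+\frac{2m_{i+1}}{m_i+m_{i+1}}(h_{i+1}-h_i),\\
(s_ih)_{i+1}&=h_{i+1}+\frac{2m_i}{m_i+m_{i+1}}(h_i-h_{i+1}).
\end{aligned}
\end{equation}
Let $G$ be the group generated by $s_1,\dots,s_{N-1}$. It fixes $\one$.

The \emph{walls} are the facets $F_L=\{x_1=0\}$ and $F_R=\{x_N=1\}$ of $\Delta$. They contain the vertices $o_L=0$ and $o_R=\one$ respectively. Their inward unit normals are $\n_L=e_1/\sqrt{m_1}$ and $\n_R=-e_N/\sqrt{m_N}$. The wall $\sigma\in\{L,R\}$ has temperature $T_\sigma=1/\beta_\sigma\in(0,\infty)$. When it is hit, the component $-u$ of the velocity along $\n_\sigma$ is replaced by a fresh random number $w>0$ with density $\beta_\sigma we^{-\beta_\sigma w^2/2}$.

The state at a hit is a point of
$$\Omega=\{z=(\sigma,x,v):\ x\in F_\sigma,\ v\perp\n_\sigma\},$$
which carries Lebesgue measure $\lambda$. The \emph{flight} $(z,w)$ starts at $x$ with velocity $v+w\n_\sigma$. It ends at the next hit, after a time $\tau$, in a state $z'$ and with incoming normal speed $u$. It is \emph{nonsingular} if it never lies on two facets of $\Delta$ at once. This is an open condition, and it fails only within a proper algebraic set.

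The \emph{word} of a flight lists its initial wall, its collisions in order, and its final wall. The number of collisions in a flight is bounded in terms of the masses \cite{Ga,Si}, so there are finitely many words. If $g\in G$ is the product of the collisions, then $g^{-1}x'=x+\tau(v+w\n_\sigma)$. Together with Liouville's theorem and conservation of energy, this gives
\begin{equation}\label{e:flux}
\tau\le 2|\one|/w,\qquad \lambda(dz)\,w\,dw=\lambda(dz')\,u\,du,\qquad |v|^2+w^2=|v'|^2+u^2.
\end{equation}

We denote the successive states by $Z_k=(\sigma_k,x^{(k)},v_k)$ and the times of the hits by $t_k$, with $t_0=0$. The normal speeds before and after hit $k$ are $u_k$ and $w_k$. We call $(w_k)$ the \emph{noise}.

A state is \emph{regular} if almost surely all flights issued from it are nonsingular. These are the states from which the dynamics is unambiguously defined. They form an absorbing set $\Oreg$ of full measure, on which $(Z_k)$ is a Markov chain with kernel $\mathcal P$. By \eqref{e:flux}, $\mathcal P$ preserves absolute continuity.

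The continuous-time process on $\Delta\times\R^N$ is denoted by $X_t$. A point of $\Delta\times\R^N$ is regular if its motion reaches a wall without a singularity and produces a regular state. Almost every point is regular.

\section{Results}\label{s:res}

\begin{definition}
The masses are \emph{resonant} if one of the following holds.
\begin{itemize}
\item[(R1)] For some $g\in G$, either $(ge_1)_1=0$ or $(ge_N)_N=0$.
\item[(R2)] For some $j$, some $l\ge j+2$ and some product $g$ of the reflections $s_j,\dots,s_{l-1}$,
$$ge_j=c_1e_j+c_2(e_{j+1}+\dots+e_l),\qquad c_2\ne0.$$
\end{itemize}
\end{definition}

In (R1) an end particle that initially moves alone is brought exactly to rest. In (R2) a single particle sets several others in exactly rigid motion. Below, $\|\cdot\|$ is the total variation norm.

\begin{theorem}\label{thm}
Let the masses be non-resonant, and let $T_L,T_R>0$ be arbitrary. The chain $(Z_k)$ has a unique invariant probability measure $\pi$ on $\Oreg$, and $\pi$ is equivalent to $\lambda$. There are $C,\theta>0$ and $\gamma_0<1$ such that
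$$\|\mathcal P^n(z,\cdot)-\pi\|\le C\gamma_0^{\,n}e^{\theta|v|^2}\qquad\text{for all }z=(\sigma,x,v)\in\Oreg,\ n\ge0.$$
\end{theorem}

The next two statements have the same hypotheses.

\begin{corollary}\label{c:flow}
The process $X_t$ has a unique invariant probability measure $\mu$ on the regular points, and $\mu$ is equivalent to Lebesgue measure. From every regular point, $\|{\rm Law}(X_t)-\mu\|=o(t^{-s})$ for each $s<1$.
\end{corollary}

\begin{corollary}\label{c:cur}
If $T_L>T_R$, then the mean energy $J$ that the left wall supplies per unit time in the steady state is strictly positive.
\end{corollary}

\begin{remark}
Some condition on the masses is needed. For equal masses a collision only exchanges labels. A particle at rest at any given point then persists forever, and there is a continuum of singular steady states.
\end{remark}

\begin{lemma}\label{l:mass}
The resonant masses lie in a countable union of proper algebraic sets. For every $N$, the masses $1,M,1,M,\dots$ are non-resonant if $M\neq1$ is rational. They are also non-resonant if $2$ is not invertible in $\mathbb Z[M,1/(1+M)]$. This includes all transcendental $M$, the golden mean, and $\sqrt2$.
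\end{lemma}

The corollaries and Lemma \ref{l:mass} are proved in the last three subsections.

\subsection{Idea of Proof of Theorem \ref{thm}}

We use Harris' theorem in the following form.

\begin{theorem}[\cite{HM}]\label{t:harris}
Let $\mathcal Q$ be a Markov kernel and $V\ge0$ a function with $\mathcal QV\le\gamma V+K$, where $\gamma<1$. Suppose that $\mathcal Q(z,\cdot)\ge\eta\nu$ on $\{V\le K'\}$, for some $K'>2K/(1-\gamma)$, some $\eta>0$ and some probability measure $\nu$. Then $\mathcal Q$ has a unique invariant probability measure $\pi$. Moreover $\pi(V)<\infty$, and $\|\mathcal Q^k(z,\cdot)-\pi\|\le C\gamma_1^k(1+V(z))$ for some $C$ and $\gamma_1<1$.
\end{theorem}

Proposition \ref{p:V} gives the first hypothesis for a power of $\mathcal P$, with $V=e^{\theta|v|^2}$. Iteration preserves the ratio $K/(1-\gamma)$. Proposition \ref{p:min} gives the second hypothesis for some power of $\mathcal P$, and hence for all larger powers. So Theorem \ref{t:harris} applies to a common power. Its unique invariant measure is also invariant for $\mathcal P$, and the estimate of Theorem \ref{thm} follows. Since $\mathcal P$ preserves absolute continuity, $\pi\ll\lambda$. The irreducibility in Proposition \ref{p:min} gives $\lambda\ll\pi$.

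\section{Potential $V$}\label{s:pot}

In this section the masses are arbitrary.

\begin{proposition}\label{p:V}
There are $n$, $\theta>0$, $\gamma<1$ and $K$ such that $V=e^{\theta|v|^2}$ satisfies $\mathcal PV\le KV$ and $\mathcal P^nV\le\gamma V+K$. From every regular state, almost surely $t_k\to\infty$ and both walls are hit.
\end{proposition}

The reason is that a wall cannot keep pushing gently unless the whole gas is cold.

\begin{lemma}\label{l:imp}
There is $C_0\ge1$ with the following property. Let $U=\max_{1\le k\le n}\max(u_k,w_k)$. If $\sum_{k=1}^nw_k>C_0U$, then $|\dot x|\le C_0U$ at some moment between just before hit $1$ and just after hit $n$.
\end{lemma}

\begin{proof}
By symmetry we may assume that the left hits carry half of the sum. Let $I_0$ run from just before the first of them to just after the last. Between left hits $\dot x_1$ can only decrease, so $|\dot x_1|\le U/\sqrt{m_1}$ on $I_0$. During $I_0$ particle $1$ receives from the left a momentum $\Pi_0\ge\frac12\sqrt{m_1}\sum w_k$.

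Suppose that $|\dot x_i|\le CU$ on $I_{i-1}$, where $i<N$, and that particle $i$ receives momentum $\Pi_{i-1}$ from the left during $I_{i-1}$. It then passes on to particle $i+1$ a momentum $\Pi_i\ge\Pi_{i-1}-2m_iCU$. For $C_0$ large, all the $\Pi_i$ are positive.

Let $I_i\subset I_{i-1}$ run from just before the first to just after the last collision of this pair in $I_{i-1}$. At each such collision, \eqref{e:coll} expresses the old and new values of $\dot x_{i+1}$ linearly through the old and new values of $\dot x_i$. Between these collisions $\dot x_{i+1}$ can only decrease. Hence $|\dot x_{i+1}|\le C'U$ on $I_i$. By induction, all velocities are $O(U)$ on $I_{N-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:V}]
Write $w_k=\xi_k/\sqrt{\beta_{\sigma_k}}$, where the $\xi_k$ are independent with law $\rho(d\xi)=\xi e^{-\xi^2/2}d\xi$. Put $S_n=\sum_{k=0}^n\xi_k^2/\beta_{\min}$. For suitable $c,C>0$, the event
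$$\mathcal E_n=\Big\{\sum_{k=1}^n\xi_k>cn\sqrt{\beta_{\max}},\quad S_n\le Cn\Big\}$$
has probability tending to one. By \eqref{e:flux}, $|v_n|^2-|v_0|^2\le S_n-\sum_{k=1}^nu_k^2$.

On $\mathcal E_n$, for large $n$, each of $w_1,\dots,w_n$ is less than $cn/C_0$. So either some $u_k\ge cn/C_0$, or Lemma \ref{l:imp} applies and gives $|v_n|^2\le c^2n^2+S_n$. In both cases
$$|v_n|^2-|v_0|^2\le Y:=S_n-(cn/C_0)^21_{\mathcal E_n}\qquad\text{if }|v_0|^2>2c^2n^2.$$
Fix $n$ with $\E Y<0$, and then a small $\theta>0$ with $\gamma=\E e^{\theta Y}<1$. The bound $|v_k|^2\le|v_0|^2+S_k$ handles the remaining initial states and also gives $\mathcal PV\le KV$.

Up to hit $n$ we have $|\dot x|^2\le E_n:=|v_0|^2+S_n$. The virial $\ip{x-\one/2}{\dot x}$ has derivative $|\dot x|^2$ and is unchanged by collisions. At hit $i$ it drops by at least $c'w_i$, where $c'>0$. Therefore
$$c'\sum_{k<i\le n}w_i\le(t_n-t_k)E_n+2|\one|\sqrt{E_n}.$$
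By the law of large numbers, $\lim_n(t_n-t_k)$ is bounded below by a positive constant independent of $k$. Thus $t_n\to\infty$. Finally, if only one wall were hit, the momentum $\ip\one{\dot x}$ would grow linearly in $n$ in absolute value, whereas it is $O(\sqrt{E_n})$.
\end{proof}

\section{Minorization Condition}\label{s:min}

A set is \emph{small} if $\mathcal P^n(z,\cdot)\ge\eta\nu$ for all its regular states $z$, with fixed $n$, $\eta>0$ and a fixed probability measure $\nu$.

\begin{proposition}\label{p:min}
For non-resonant masses the chain on $\Oreg$ is $\lambda$-irreducible and aperiodic, and every set $\{|v|^2<K\}$ is small.
\end{proposition}

The proof has three steps. Proposition \ref{p:dens} shows that the noise creates a density within the span of the unfolded wall normals. Proposition \ref{p:all} shows that all velocities in this span can be used. Proposition \ref{p:full} concludes that the span is $\R^N$.

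To state them we first enlarge $\Omega$ so that the dynamics becomes continuous. The construction is a version of the real spectrum with its constructible topology \cite{BCR}.

Let $\F=\mathbb Q(\sqrt{m_1},\dots,\sqrt{m_N})$, a countable field. A state is \emph{generic} if its $2N-2$ free coordinates are algebraically independent over $\F$.

\begin{definition}
Let $z^j=(\sigma,x^j,v^j)$ be generic states with bounded velocities. Suppose that each polynomial over $\F$ in the free coordinates has an eventually constant sign along this sequence. The \emph{limit state} $\hat z$ defined by $(z^j)$ consists of $\sigma$ and the list of these signs. Its \emph{shadow} is $\lim z^j\in\Omega$.
\end{definition}

Give the set $\hat\Omega$ of limit states the product topology, which is metrizable. For rational $K$, let $\hat\Omega_K$ be the set where eventually $|v^j|^2<K$. It is open, and it is compact by a diagonal argument. The shadow map is continuous and onto.

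\begin{lemma}\label{l:feller}
Let $(z^j)$ define $\hat z$. For all but countably many $w$, the flights $(z^j,w)$ are nonsingular and eventually have the same word, their durations converge, and their endpoints define a limit state. These data depend only on $(\hat z,w)$. If $\hat z_i\to\hat z$, the data converge for all but countably many $w$.
\end{lemma}

\begin{proof}
If $w$ is transcendental over each field $\F(z^j)$, the flights are nonsingular. Their endpoints are generic, because $(z,w)\mapsto(z',u)$ is birational over $\F$ for a fixed word.

Prescribing the word, the sign of a polynomial at $z'$, or a rational bound on $\tau$ defines a semialgebraic set $B$ of pairs $(z,w)$ over $\F$. Its sections $B_z$ have a bounded number of boundary points. Let $I$ be an interval with rational endpoints. By the Tarski--Seidenberg theorem, the statements $I\subset B_z$ and $I\cap B_z=\emptyset$ are decided by the signs of finitely many polynomials in $z$ over $\F$. Hence all but finitely many $w$ are interior to an $I$ for which one of the two statements holds for all large $j$. The same finitely many signs persist near $\hat z$. Since there are only countably many sets $B$, the lemma follows.
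\end{proof}

We obtain a Feller chain $\hat Z_k$ on $\hat\Omega$, for which the probability of each finite sequence of words is continuous in $\hat z$. The trajectories of the $z^j$ converge to a \emph{shadow trajectory}. This is a broken line in $\Delta$, along which each $s_i$ of a word is applied at a time when $x_i=x_{i+1}$. We keep the notation $t_k,u_k,v_k$ for it. A shadow flight may be singular, and $\tau$ or $u$ may vanish.

If the shadow of $\hat z$ is regular, then the shadow trajectory is almost surely its true trajectory. The proof of Proposition \ref{p:V} rests on pathwise inequalities that pass to the limit, so the proposition holds for all limit states.

We now unfold the trajectory. Let $G_k\in G$ be the product of all collisions before hit $k$, and put $\n_k=G_k^{-1}\n_{\sigma_k}$. After hit $k$ the unfolded motion follows a line $t\mapsto y_k+td_k$, and
\begin{equation}\label{e:unf}
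d_k=d_{k-1}+(w_k+u_k)\n_k,\qquad u_k=-\ip{d_{k-1}}{\n_k}.
\end{equation}

\begin{definition}
Let $W(\hat z)$ be the span of all values that the $\n_k$, $k\ge0$, take with positive probability. Put
$$r=\min_{\hat z\in\hat\Omega}\dim W(\hat z),\qquad \mathcal R=\{\hat z:\dim W(\hat z)=r\}.$$
\end{definition}

These objects do not depend on the temperatures. They have the following properties.
\begin{itemize}
\item Each $W(\hat z)$ is defined over $\F$. By Proposition \ref{p:V} it meets both $G\n_L$ and $G\n_R$.
\item We have $W(\hat z')\supset W(\hat z)$ for $\hat z'$ near $\hat z$. So $\mathcal R$ is closed, and $W$ is locally constant on $\mathcal R$.
\item Almost surely $W(\hat Z_k)\subset G_kW(\hat z)$. So $\mathcal R$ is absorbing, and on $\mathcal R$ equality holds.
\item Multiplying $v$ and the noise by a common positive factor preserves all words. So $W$ and $\mathcal R$ are invariant under multiplication of the velocities by a positive rational. By compactness of $\hat\Omega_1$, the function $W$ takes finitely many values on $\mathcal R$.
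\end{itemize}

For $\hat z\in\mathcal R$ with shadow $(\sigma,x,v)$ and $W=W(\hat z)$, the \emph{leaf coordinates} are $a=(P_Wx,P_Wv)$. They belong to the affine space
$$A_{\sigma,W}=\{(q,v)\in W\times W:\ \ip{q-o_\sigma}{\n_\sigma}=\ip v{\n_\sigma}=0\}$$
of dimension $2r-2$. Let $a_k$ be the leaf coordinates of $\hat Z_k$.

\begin{proposition}\label{p:dens}
Let $\hat z\in\mathcal R$. Almost surely there is $k_0\ge1$ such that $u_k>0$ for all $k\ge k_0$ and, for all large $n$, the rational map
$$(w_{k_0},\dots,w_n)\mapsto(y_n,d_n)$$
has rank $2r$ at the realized noise. Here the words and the earlier noise are held fixed.
\end{proposition}

The map to $(a_{n+1},t_{n+1})$ is then a submersion. The preimage of a null set under a submersion is null, so we obtain the following.
\begin{itemize}
\item[$(*)$] Suppose that for each $n$ and each sequence of $n$ words we prescribe a Lebesgue null set of values of $(a_n,t_n)$. Then the probability of landing in the prescribed set tends to $0$ as $n\to\infty$.
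\end{itemize}

\begin{proposition}\label{p:all}
There is a nonempty set $\mathcal T$ of triples $(\sigma,W,x)$, with $x\in F_\sigma$ and $W\ni\n_\sigma$ one of the values of $W(\cdot)$ on $\mathcal R$, that has the following properties.
\begin{itemize}
\item[(a)] The norms $|P_{W^\perp}x|$ and $|P_{W^\perp}(x-\one)|$ are constant on $\mathcal T$.
\item[(b)] Let $(\sigma,W,x)\in\mathcal T$. For almost every $d\in W$ with $\ip d{\n_\sigma}>0$ there is a shadow flight from $x$ with initial velocity $d$ and with $u>0$, whose product $g$ and endpoint $x'\in F_{\sigma'}$ satisfy $(\sigma',gW,x')\in\mathcal T$.
\item[(c)] If $(\sigma,W,x)\in\mathcal T$ and the equation of a facet of $\Delta$ holds at $x$, then it holds on all of $x+(W\cap\n_\sigma^\perp)$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{p:full}
If the masses are non-resonant, then $r=N$.
\end{proposition}

\subsection{Creating a density: proof of Proposition \ref{p:dens}}

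Put $W=W(\hat z)$.

\emph{Step 1: every tail of $(\n_k)$ spans $W$.} Each point of $\mathcal R$ has $r$ sequences of words of positive probability whose last normals form a basis of its space. By compactness, their lengths are bounded above and their probabilities are bounded below on $\mathcal R\cap\hat\Omega_K$. For large $K$ the chain visits this set infinitely often, by Proposition \ref{p:V}. The conditional Borel--Cantelli lemma shows that infinitely many $\n_k$ lie outside any given proper subspace of $W$. Only countably many subspaces are spanned by normals, so the claim holds almost surely.

\emph{Step 2: eventually $u_k>0$.} For fixed words, \eqref{e:unf} shows that $d_k$ is an affine function of the noise, and
$$\partial d_k/\partial w_j\in\n_j+{\rm span}(\n_{j+1},\dots,\n_k).$$
Once $\n_0,\dots,\n_k$ span $W$, so do these derivatives. Then $u_{k+1}$ is a nonconstant affine function of the noise, and it vanishes with probability zero.

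\emph{Step 3: the rank.} Fix $k_0\ge1$, condition on the earlier noise, and work on the event that $u_k>0$ for all $k\ge k_0$. Hit $k$ changes only the components of $(y,d)$ along $\n_k$. With $b_k=\ip{o_{\sigma_k}}{\n_k}$, the change is
\begin{equation}\label{e:hit}
(b_k+t_ku_k,\,-u_k)\ \longmapsto\ (b_k-t_kw_k,\,w_k).
\end{equation}
Let $\mathcal K_k$ be the space of all $(A,B)\in W\times W$ such that $\ip A{\delta y_k}+\ip B{\delta d_k}=0$ for every variation of $w_{k_0},\dots,w_k$. We must show that $\mathcal K_k=0$ eventually.

Differentiating \eqref{e:hit} shows how $\mathcal K_k$ is obtained from $\mathcal K_{k-1}$. One keeps the pairs that satisfy
\begin{equation}\label{e:con}
\ip{B-t_kA}{\n_k}=0,
\end{equation}
and one replaces their components along $\n_k$ by
\begin{equation}\label{e:prop}
(\kappa_k/w_k,\ t_k\kappa_k/w_k),\qquad\text{where }\kappa_k=-u_k\ip A{\n_k}.
\end{equation}
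In particular $\dim\mathcal K_k$ is non-increasing. Once it has become constant, \eqref{e:con} discards nothing.

It therefore suffices to fix $k_1$, condition on the noise up to $k_1$, and take one vector from a measurably chosen basis of $\mathcal K_{k_1}$. We propagate it by \eqref{e:prop} and show that, almost surely, it is zero if it satisfies \eqref{e:con} for all $k>k_1$.

Let $j>k_1$, and let $l>j$ be the first index with $\chi:=\ip{\n_j}{\n_l}\neq0$. It exists by Step 1. Fix the words and all the noise except $w=w_j$. The hits strictly between $j$ and $l$ involve only components orthogonal to $\n_j$, and these do not depend on $w$. Hence, with constants $C_1,\dots,C_4$ and $\kappa_j$ independent of $w$,
$$u_l=C_1-\chi w,\qquad t_l-t_j=C_2/u_l,\qquad \kappa_l=-u_l(C_3+\chi\kappa_j/w).$$
The left side of \eqref{e:con} at hit $l$ equals
\begin{equation}\label{e:l}
C_4-\frac{C_2}{C_1-\chi w}\Big(C_3+\frac{\chi\kappa_j}{w}\Big).
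\end{equation}

Suppose $\kappa_j\ne0$. Then $\kappa_l=0$ for only finitely many $w$. If $C_2\ne0$, then \eqref{e:l} also vanishes for only finitely many $w$. So, almost surely, $\kappa_j\neq0$ and \eqref{e:con} imply that $t_l=t_j$ and $\kappa_l\ne0$. Repeating this gives infinitely many hits at the same time, contrary to Proposition \ref{p:V}.

Thus $\kappa_j=0$ for all $j>k_1$. Then $A$ and $B$ never change and are orthogonal to all later normals. By Step 1 they vanish. \qed

\subsection{Reversing time: proof of Proposition \ref{p:all}}\label{ss:rev}

The statement does not involve the temperatures, so we take $\beta_L=\beta_R=1$. The $w_k$ are then independent with law $\rho$.

\subsubsection{Frozen states}

Let $W\ni\n_\sigma$ be defined over $\F$. Let $\mathcal L_W$ be the $\F$-space of affine functions $\ell(x)=\ip hx+c$ with $h\in\F^N\cap W^\perp$ and $c\in\F$. A prime will denote the linear part of an affine function.

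A convergent sequence of states $(\sigma,x^j,v^j)$ is \emph{frozen} for $W$ if, for every nonzero $\ell\in\mathcal L_W$, the number $\ell(x^j)$ eventually has a constant nonzero sign and
$$\ell'(v^j)/\ell(x^j)\to0.$$
The signs define a total order $\prec$ on $\mathcal L_W$. We call $p=(\sigma,W,\prec)$ the \emph{label} of the sequence. For the limit $(\sigma,x,v)$, the label determines $P_{W^\perp}x$, and $v\in W$. The pair $(p,a)$, where $a=(P_Wx,v)$, is called the \emph{data} of the sequence. A pair is \emph{admissible} if it is the data of some frozen sequence.

We call $\hat z\in\mathcal R$ frozen if its defining sequences are frozen for $W(\hat z)$. This is a closed condition. All the kicks in \eqref{e:unf} lie in $W$, so along the unfolded trajectory of $z^j$ the function $\ell$ equals $\ell(x^j)+t\ell'(v^j)$. Frozen states therefore form an absorbing set.

Frozen states exist. Take any $\hat z\in\mathcal R$. For nonconstant $\ell\in\mathcal L_W$, the ratio $-\ell(x^j)/\ell'(v^j)$ converges in $[-\infty,\infty]$, and these limits form a countable set. By $(*)$, with positive probability some $t_n$ avoids this set. At the state $\hat Z_n$ each ratio $\ell'(v^j)/\ell(x^j)$ is then bounded. Multiply the velocities of $\hat Z_n$ by rationals tending to $0$. Any limit point belongs to $\mathcal R$ and is frozen.

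The two norms in (a) are conserved along trajectories of frozen states. Fix values that they take, and let $\mathcal R_0$ be the set of frozen states with these values. It is nonempty, closed, absorbing and invariant under rational scaling of the velocities.

We shall use that \emph{labels move isometrically}. Identify $\ell$ with $(h,c)\in\R^N\times\R$. The closure of the positive cone of $\prec$ is a half-space in the real span of $\mathcal L_W$. Let $\varphi_1$ be its inner unit normal. Repeat the construction on $\mathcal L_W\cap\varphi_1^\perp$, and so on. After at most $N+1$ steps we have vectors $\varphi_i$ that determine $\prec$ lexicographically (compare \cite{Ro}).

Thus $p$ is encoded, in a Borel way, by the point $(\pm1,P_W,\varphi_1,\varphi_2,\dots)$ of a fixed Euclidean space, where the sign records the wall and missing vectors are zero. A word $\omega$ with product $g$ maps $W$ to $gW$ and $(h,c)$ to $(gh,c)$. So it acts on labels by an isometry $p\mapsto\omega p$ of this space.

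\subsubsection{Flights within a leaf}

Let $\mathcal A$ be the finite set of functions $\alpha_0\circ g$, where $\alpha_0$ is one of $x_1$, $x_{i+1}-x_i$, $1-x_N$, and $g$ is the product of an initial part of a word. Given $(p,a)$ and $w$, consider the segment
$$x+t(v+w\n_\sigma),\qquad 0\le t\le2|\one|/w.$$
We call $(a,w)$ \emph{clean} for $p$ if this segment
\begin{itemize}
\item lies in no hyperplane $\{\alpha=0\}$ with $\alpha\in\mathcal A$ and $\alpha'|_W\ne0$, and
\item meets no set $\{\alpha_1=\alpha_2=0\}$ with $\alpha_1,\alpha_2\in\mathcal A$ and $\alpha_1'|_W,\alpha_2'|_W$ linearly independent.
\end{itemize}
This condition is open and invariant under scaling of $(v,w)$. For fixed $p,v,w$ it excludes only a null set of $q$.

\begin{lemma}\label{l:leaf}
Let $(p,a)$ be admissible and $(a,w)$ clean. There is a word $\omega(p,a,w)$ such that, for every frozen sequence $z^j$ with these data and every $w^j\to w$, the flights $(z^j,w^j)$ are eventually nonsingular with this word. All nearby $(a,w)$ are admissible and clean, and they have the same word.
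\end{lemma}

\begin{proof}
The word is determined by the order in which the unfolded line crosses the hyperplanes of $\mathcal A$. If $\alpha'|_W=0$, then $\alpha\in\mathcal L_W$, and for large $j$ there is no crossing in bounded time. All other crossings of the limiting segment are transversal.

Two of them can occur at the same limiting time only if $\alpha_2'|_W=c\,\alpha_1'|_W$ with $c\in\F$. Then $\ell=\alpha_2-c\alpha_1$ belongs to $\mathcal L_W$. If $\ell=0$, the two hyperplanes coincide. Otherwise $\prec$ gives the sign of $\alpha_2$ at the moment when $\alpha_1$ vanishes, and this orders the two crossings.

All these comparisons persist for nearby $(a,w)$. Translating the sequence by small vectors of $W\cap\n_\sigma^\perp$ realizes the nearby data. The translated positions stay in $F_\sigma$: by cleanness at $t=0$, each facet equation that varies along $W\cap\n_\sigma^\perp$ is strictly positive at $x$.
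\end{proof}

Suppose that the last normal of $\omega=\omega(p,a,w)$ lies in $W$. Then $u>0$, and the endpoints form a frozen sequence with data $(\omega p,a')$. We record three consequences.
\begin{itemize}
\item[(i)] As in \eqref{e:flux}, the map $(a,w)\mapsto(a',u)$ preserves $\Gamma\otimes\rho$, where $\Gamma(da)=e^{-|v|^2/2}dq\,dv$.
\item[(ii)] Write $a'=(q',v')$. If $((q',-v'),u)$ is clean for $\omega p$, then Lemma \ref{l:leaf} applies to the reversed flights. So $(\omega p,a',u)$ determines $\omega$ and $(p,a,w)$.
\item[(iii)] For fixed words, noise and initial $v$, the velocities do not depend on $q$, and the position at each later hit is an invertible affine function of $q$. By Fubini's theorem, for fixed $p,v$ and almost every $q$, all flights from a frozen state with these data are almost surely clean.
\end{itemize}

\subsubsection{An entropy identity}

By the Feller property and Proposition \ref{p:V}, there is a stationary chain on $\mathcal R_0$. Let $(p_k,a_k)$ be its data, $\nu$ their common law, and $\Lambda$ the law of $p_k$. The label $p_n$ is determined by $p_0$ and the words. Hence $(*)$ shows that $\nu$ vanishes on every Borel set whose sections in $a$ are all null. So
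$$\nu=f(p,a)\,\Lambda(dp)\,\Gamma(da)$$
for some density $f$. In particular, the flights and their reversals are almost surely clean.

We need a standard fact. If $Y_0$ and $Y_1$ have the same law and $(Y_0-Y_1)^-$ is integrable, then
\begin{equation}\label{e:cob}
\E(Y_0-Y_1)=0.
\end{equation}
To see this, truncate both variables at $\pm K$ and apply monotone convergence to the positive and negative parts of the difference.

\begin{lemma}\label{l:rev}
For every $n$, the law of $(p_n,a_n,u_1,\dots,u_n)$ is $\nu\otimes\rho^{\otimes n}$.
\end{lemma}

\begin{proof}
By induction and the Markov property it suffices to treat $n=1$. Let $Q$ be the law of $(p_1,a_1,u_1)$. By (ii), different words contribute to disjoint sets. By (i), the word $\omega$ contributes $f(p_0,a_0)\,(\omega\Lambda)\otimes\Gamma\otimes\rho$ on its set. Since $p_1$ has law $\Lambda$, the part of $\omega\Lambda$ that is singular with respect to $\Lambda$ contributes nothing. Since $(p_1,a_1)$ has law $\nu$, we get $Q\ll\nu\otimes\rho$, with density
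$$D=H\,\frac{f(p_0,a_0)}{f(p_1,a_1)},\qquad H=\frac{d(\omega\Lambda)}{d\Lambda}(p_1).$$
Because $\omega$ is an isometry, the Besicovitch differentiation theorem \cite[Thm.~2.12]{Ma} gives almost surely
$$H=\lim_{\varepsilon\to0}H_\varepsilon,\qquad H_\varepsilon=\frac{\Lambda(B(p_0,\varepsilon))}{\Lambda(B(p_1,\varepsilon))}.$$

A ball of radius $\varepsilon$ is covered by a bounded number $C$ of sets of diameter less than $\varepsilon$. So for every probability measure $\Lambda'$,
$$\int\frac{\Lambda'(B(p,\varepsilon))}{\Lambda(B(p,\varepsilon))}\,\Lambda(dp)=\int\Lambda'(dp')\int_{B(p',\varepsilon)}\frac{\Lambda(dp)}{\Lambda(B(p,\varepsilon))}\le C.$$
Take $\Lambda'=\omega^{\pm1}\Lambda$ and sum over the finitely many words. This bounds $\E H_\varepsilon$ and $\E H_\varepsilon^{-1}$ uniformly in $\varepsilon$. The variables $\log H_\varepsilon$ are therefore uniformly integrable, and they have mean zero by \eqref{e:cob}. Hence $\E\log H=0$.

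Since $\E D^{-1}\le1$, the negative part of $\log D$ is integrable. So \eqref{e:cob} applies to $\log f(p_0,a_0)-\log f(p_1,a_1)$. We conclude that the relative entropy $\E\log D$ vanishes, that is, $Q=\nu\otimes\rho$.
\end{proof}

\subsubsection{All velocities occur}

Let $\mathcal U_p=\{a:f(p,a)>0\}$. We claim that for $\Lambda$-almost every $p$ there is a set $B_p$ such that, up to a null set,
\begin{equation}\label{e:prod}
\mathcal U_p=B_p\times(W\cap\n_\sigma^\perp).
\end{equation}

By Lemma \ref{l:rev} and (ii), there is a $\Lambda$-null set $\mathcal N$ of labels with the following property. If $p'\notin\mathcal N$, then for every $n$, almost every $a'\in\mathcal U_{p'}$ and almost every $(u_1,\dots,u_n)$, the $n$ reversed flights are clean and lead back to data at which $f>0$.

For $\Lambda$-almost every $p$, almost every $a\in\mathcal U_p$ has two further properties. First, $(p,a)$ is the data of a state in $\mathcal R_0$. Second, the chain started there almost surely satisfies $p_n\notin\mathcal N$ and $a_n\in\mathcal U_{p_n}$ for all $n$. Fix such a $p$.

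Take such an $a=(q,v)$, with $q$ outside the null set that (iii) excludes for zero initial velocity. Scaling the velocity down and taking a limit point gives a state of $\mathcal R_0$ with data $(p,(q,0))$. Apply Proposition \ref{p:dens} to this state. We obtain $n$ and a noise vector at which the flights are clean and the map from the noise to $a_n$ is a submersion. Let $p'$ be the final label.

By Lemma \ref{l:leaf} and the implicit function theorem, there are a neighbourhood $O$ of $q$, a number $K>0$ and a nonempty open set $U$ with the following property. From every point of
$$O_K=O\times\{|v|<K\},$$
the same words lead with positive probability into any subset of $U$ of positive measure. Scaling the velocities and the noise by a common factor shows that this holds for \emph{every} $K$, with a rescaled $U$.

Suppose that $\mathcal U_p\cap O_K$ has positive measure. Then $p'\notin\mathcal N$, and almost all of $U$ lies in $\mathcal U_{p'}$. Suppose that $O_K\setminus\mathcal U_p$ also has positive measure. By (i), the trajectories that go from this set to $U$ along our words give a set of $(a_n,u_1,\dots,u_n)$ of positive measure. Their reversals end where $f=0$, which contradicts $p'\notin\mathcal N$.

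So, up to a null set, $O\times(W\cap\n_\sigma^\perp)$ is either contained in $\mathcal U_p$ or disjoint from it. Countably many sets $O$ cover all the points $q$ considered, and \eqref{e:prod} follows.

By \eqref{e:prod}, the conditional law of the velocity $d=v+w\n_\sigma$ given $(p,q)$ is equivalent to Lebesgue measure on a half-space of $W$. Consider the pairs $(p,q)$ for which this is true, for which almost every $v$ comes from a state of $\mathcal R_0$, and for which (c) holds. They have full measure, because $q$ has a conditional density.

Remove the pairs from which one step leaves this set with positive probability, and repeat this countably many times. By stationarity only a null set is removed. The triples $(\sigma,W,x)$ of the remaining pairs form $\mathcal T$. \qed

\subsection{Finding a resonance: proof of Proposition \ref{p:full}}

\emph{Step 1: $x$ and $\one$ belong to $W$ for every triple in $\mathcal T$.}
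Choose triples $(\sigma,W,x^j)\in\mathcal T$, with $\sigma$ and $W$ fixed, such that $x^j\to x$ and $|x-\one|$ is the supremum of the distance to $\one$ over $\mathcal T$. Let $\mathcal N_L$ be the set of vectors in $W\cap G\n_L$ supported on $\{i:x_i=0\}$. Let $\mathcal N_R$ be the set of vectors in $W\cap G\n_R$ supported on $\{i:x_i=1\}$. Their spans $W_L$ and $W_R$ are orthogonal. We have $\ip\one\n=\sqrt{m_1}$ on $\mathcal N_L$ and $\ip\one\n=-\sqrt{m_N}$ on $\mathcal N_R$.

Suppose that $W\ne W_L$. If $W_R\ne0$, put $h=-P_{W_R}\one$. Otherwise take any nonzero $h\in W\cap W_L^\perp$, with its sign chosen so that $\ip{x-\one}h\ge0$. In both cases $h\neq0$ and $\ip{x-\one}h\ge0$. For $\varepsilon>0$, every $d\in W$ close enough to $h+\varepsilon P_{W_L}\one$ satisfies
\begin{equation}\label{e:in}
\ip d\n>0\qquad\text{for all }\n\in\mathcal N_L\cup\mathcal N_R.
\end{equation}
This includes $\n=\n_\sigma$. Choose such a $d$ for which (b) applies at every $x^j$.

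Along a subsequence, the flights from the $x^j$ have a common word and their durations tend to some $\tau$. Let $\sigma'$ be the final wall and $\n\in W$ its unfolded normal, so that $\ip d\n<0$. If $\tau=0$, then the word involves only facets that contain $x$. In that case $\n\in\mathcal N_L\cup\mathcal N_R$, contrary to \eqref{e:in}. So $\tau>0$, and
$$\tau|d|\ge-\tau\ip d\n=\ip{x-o_{\sigma'}}\n\ge c>0.$$
Here $c$ depends only on $x$, because there are finitely many words.

The group $G$ preserves the distance to $\one$, so the choice of $x$ gives $|x+\tau d-\one|\le|x-\one|$. It follows that $2\ip{x-\one}d+c|d|\le0$. Letting $d\to h$ gives a contradiction.

Thus $W=W_L$. If $x_N>0$, then all vectors of $W$ have last coordinate zero. Since $W$ meets $G\n_R$, this is (R1). Hence $x=0$, and by (a), $P_{W^\perp}x=0$ throughout $\mathcal T$. The mirror argument, which maximizes $|x|$, gives $P_{W^\perp}(x-\one)=0$ throughout $\mathcal T$.

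\emph{Step 2: straight flights.}
Let $(\sigma,W,x)\in\mathcal T$. Call $i$ \emph{locked} if $h_i=h_{i+1}$ for all $h\in W$. In that case $s_i$ fixes $W$ pointwise. The space $W$ is spanned by $\one$ and $W\cap\n_\sigma^\perp$, and $o_\sigma\in x+(W\cap\n_\sigma^\perp)$. So (c) shows that every unlocked gap $x_{i+1}-x_i$ is positive, and that $x$ is not on the opposite wall $\sigma'$.

Consider the points $x'\in W\cap F_{\sigma'}$ that are off $F_\sigma$ and have positive unlocked gaps. They form a relatively open set that accumulates at $o_{\sigma'}$, as one sees by translating $\varepsilon x$ along $\one$. A flight aimed at such an $x'$ has only locked collisions, so it is straight and ends at $x'$. By (b), $(\sigma',W,x')\in\mathcal T$ for almost every such $x'$.

Consequently, every $W$ that occurs in $\mathcal T$ occurs with both walls, and so contains $e_1$. It also occurs with points of $F_R$ arbitrarily close to $\one$.

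\emph{Step 3: one collision.}
Suppose that $r<N$. Let $j$ be the largest number such that every $W$ occurring in $\mathcal T$ contains $e_1,\dots,e_j$. Then $1\le j<N$. Choose $(R,W,x)\in\mathcal T$ with $e_{j+1}\notin W$ and $x$ close to $\one$. Let $l\ge j+1$ be maximal such that $j+1,\dots,l-1$ are locked, and put $e_*=e_{j+1}+\dots+e_l$.

Take $d=-\one+\kappa e_j$. Choose $\kappa>0$ so that particle $j$ reaches particle $j+1$ at the moment when particle $1$ is at a small distance $\delta$ from the left wall. Since $x$ is close to $\one$, the number $\kappa$ is small. All particles therefore move left with speeds in $[1/2,2]$, whatever collisions occur.

The other unlocked gaps do not decrease before that moment, and the flight ends at most $2\delta$ later. If $\delta$ is small compared with these gaps, they stay positive throughout the flight. The same is true for all nearby $d\in W$. We replace $d$ by a nearby velocity to which (b) applies.

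The collisions of this flight are among $s_j,\dots,s_{l-1}$, apart from locked collisions elsewhere. The latter fix $W$ and commute with the former, since $j-1$ and $l$ are not locked. So the flight ends at
$$\big(L,\ gW,\ g(x+\tau d)\big)\in\mathcal T,$$
where $g$ is a product of $s_j,\dots,s_{l-1}$. By the definition of $j$, $e_j\in gW$. Thus $g^{-1}e_j$ lies in $W$ and is supported on $\{j,\dots,l\}$, which means that
$$g^{-1}e_j=c_1e_j+c_2e_*.$$

Suppose that $c_2=0$. Conservation of momentum gives $c_1=1$. Since $g$ fixes $e_j+e_*$, it then fixes both $e_j$ and $e_*$. So it preserves the $j$-th coordinate and the centre of mass of particles $j+1,\dots,l$. At $x+\tau d$ the former exceeds the latter. This is impossible, because $g(x+\tau d)\in\Delta$.

Hence $c_2\ne0$. If $l=j+1$, then $e_{j+1}\in W$, contrary to our choice. If $l\ge j+2$, we have (R2). Therefore $r=N$. \qed

\subsection{Proof of Proposition \ref{p:min}}

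Now $\mathcal R=\hat\Omega$ and $W=\R^N$, so the leaf coordinates are all the coordinates. Call $z\in\Omega$ \emph{good} if, for some $n$ and some noise, the first $n$ flights are nonsingular and the map from the noise to $(Z_n,t_n)$ is a submersion. By the implicit function theorem, a good state has a neighbourhood $O$ such that
\begin{equation}\label{e:loc}
\mathbb P_{z'}\big((Z_n,t_n)\in\cdot\,\big)\ge\eta\,{\rm Leb}|_{U\times I}\qquad\text{for all regular }z'\in O.
\end{equation}
Here $\eta>0$, $U$ is a nonempty bounded open set and $I$ is an interval.

By Proposition \ref{p:dens}, every regular state is good. By (iii) and Lemma \ref{l:leaf}, the state $(\sigma,x,0)$ is regular for almost every $x$. By scaling, such an $x$ has a neighbourhood $O_x$ for which a bound of the form \eqref{e:loc} holds on $O_x\times\{|v|<K\}$, for every $K$.

Let $\Phi$ be a bounded measurable function such that $\Phi(Z_1)=\zeta\Phi(Z_0)$ almost surely, for $\lambda$-almost every $Z_0$, where $|\zeta|=1$. We show that $\Phi$ is constant almost everywhere. By \eqref{e:loc} it is constant almost everywhere on each set $O_x\times\{|v|<K\}$, so it depends on $(\sigma,x)$ only. Any two relatively interior points of opposite walls are joined by a flight without collisions. Hence $\Phi$ equals a constant $\Phi_\sigma$ on each wall, and $\Phi_R=\zeta\Phi_L$. Flights from the left wall to itself have positive measure: let particle $2$ be close to that wall and approach it fast. So $\Phi_L=\zeta\Phi_L$, and $\Phi$ is constant.

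Let $\lambda(B)>0$, and let $B'$ be the set of regular states from which $B$ is almost surely never visited at a step $k\ge1$. This set is absorbing and does not depend on the temperatures. For $\beta_L=\beta_R=1$ the finite measure $e^{-|v|^2/2}\lambda$ is invariant, by \eqref{e:flux}. So the indicator of $B'$ is a function $\Phi$ as above with $\zeta=1$, and it cannot equal $1$ almost everywhere. Thus $\lambda(B')=0$, and \eqref{e:loc} shows that $B'$ is empty. This proves irreducibility.

A cycle of period $k>1$ \cite[Thm.~5.4.4]{MT} would give a nonconstant $\Phi$ with $\zeta=e^{2\pi i/k}$. So the chain is aperiodic.

It remains to obtain uniformity. By $(*)$, from each $\hat z\in\hat\Omega$ the shadow of some $\hat Z_n$ is good with positive probability. So there is a continuous function $0\le\psi\le1$ on $\Omega$, supported in one of the sets $O$, whose expectation at step $n$ is positive. By the Feller property, finitely many pairs $(n,\psi)$ and a single lower bound $\delta>0$ serve all of the compact set $\hat\Omega_K$.

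Every regular state with $|v|^2<K$ is the shadow of a point of $\hat\Omega_K$. These states are therefore covered by finitely many sets $\{\mathcal P^n\psi\ge\delta\}$, each of which is small by \eqref{e:loc}. For an irreducible aperiodic chain, a finite union of small sets is small \cite[Prop.~5.5.5 and Thm.~5.5.7]{MT}. This proves Proposition \ref{p:min}, and with it Theorem \ref{thm}. \qed

\subsection{Proof of Corollary \ref{c:flow}}

By \eqref{e:flux}, $\bar\tau=\E_\pi t_1$ is finite. So the suspension of $\pi$ is an invariant probability measure $\mu$. At a point of the flight $(z,w)$ its Lebesgue density is
$$\bar\tau^{-1}\phi(z)e^{-\beta_\sigma w^2/2},\qquad \phi=\beta_\sigma\frac{d\pi}{d\lambda},$$
which is positive almost everywhere.

Fix one set $O$ as in \eqref{e:loc}. At a visit to $O$, split the law of the next $n$ steps so that with probability $\eta\,{\rm Leb}(U\times I)$ a success occurs, and given success the final state and the elapsed time are uniform on $U\times I$. Repeat this at the next visit after these $n$ steps.

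Let $\Sigma_0<\Sigma_1<\dots$ be the times at which successful blocks end. After $\Sigma_k$ the process has a fixed law and is independent of $\Sigma_0,\dots,\Sigma_k$. That is, $X_t$ is wide-sense regenerative. Its cycle lengths are absolutely continuous.

By geometric ergodicity, the number $k_*$ of hits before a success has an exponential moment \cite[Ch.~15]{MT}. This holds from any regular state and from the uniform law on $U$. We have $t_{k_*}\le\sum_{k<k_*}2|\one|/w_k$, and the moments of $1/w_k$ of each order below $2$ are bounded. By H\"older's inequality, the delay and the cycle lengths have all moments of order below $2$.

For a wide-sense regenerative process with spread-out cycle lengths, finite moments of order $1+s$ of the delay and the cycle length imply that the total variation distance to the stationary version is $o(t^{-s})$ \cite[Ch.~10]{Th}. The limit does not depend on the initial point. It is therefore the only invariant probability measure on the regular points, and it equals $\mu$. \qed

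\subsection{Proof of Corollary \ref{c:cur}}

We use the usual entropy production argument. In the stationary chain
$$J=\E\big[(w_1^2-u_1^2)1_{\{\sigma_1=L\}}\big]/2\bar\tau,$$
and the right wall supplies $-J$. By \eqref{e:flux}, the density $D$ of the law of $(Z_1,u_1)$ with respect to the law of $(Z_1,w_1)$ satisfies
$$\log D=\log\phi(Z_0)-\log\phi(Z_1)+\tfrac12\big(\beta_{\sigma_1}u_1^2-\beta_{\sigma_0}w_0^2\big).$$
By \eqref{e:cob}, $(\beta_R-\beta_L)\bar\tau J=\E\log D\ge0$, with equality only if $D=1$ almost surely.

Suppose that $D=1$, and condition on $(Z_0,w_0)$. The sum
$$\Xi_n=\tfrac12\sum_{k=1}^n\beta_{\sigma_k}(w_k^2-u_k^2)$$
then telescopes. For fixed words it is a measurable function of the line $(y_n,d_n)$. A graph is a null set, so almost surely the map from the noise to $(y_n,d_n,\Xi_n)$ is not a submersion. By Proposition \ref{p:dens}, for all large $n$ there is therefore a unique pair $(A,B)$ with
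$$\delta\Xi_n=\ip A{\delta y_n}+\ip B{\delta d_n}.$$
Differentiating \eqref{e:hit} shows that these pairs propagate as in \eqref{e:con} and \eqref{e:prop}, with one change. The quantity $\ip{B-t_kA}{\n_k}$ now equals $-\beta_{\sigma_k}u_k$ before hit $k$ and $\beta_{\sigma_k}w_k$ after it.

Suppose that the rank is full after hit $j-1$, that hit $j$ is on the left, that hit $j+1$ is on the right, and that $\chi=\ip{\n_j}{\n_{j+1}}\ne0$. As in \eqref{e:l}, $w=w_j$ must satisfy
$$C_4+\chi\beta_Lw-\frac{C_2}{C_1-\chi w}\Big(C_3+\frac{\chi\kappa_j}w\Big)=-\beta_R(C_1-\chi w).$$
The two sides are rational functions of $w$ with different slopes at infinity. So this event has probability zero.

To reach a contradiction, it suffices by stationarity to exhibit one nonsingular flight from $L$ to $R$ with $\chi\neq0$. On the whole line, give the particles strictly decreasing velocities. Place them successively so that particle $i$ meets particle $i+1$ very soon after its collision with particle $i-1$, before any other collision can occur. On a suitable time interval the collisions are then exactly $s_1,\dots,s_{N-1}$, in this order. Adding a large common velocity and rescaling the line turns this motion into a flight from $L$ to $R$. By \eqref{e:coll}, $(s_{N-1}\cdots s_1e_1)_N\ne0$, so $\chi\ne0$. \qed

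\subsection{Proof of Lemma \ref{l:mass}}

Let the masses alternate between $m$ and $M$. Let $\mathcal O\subset\R$ be a ring containing $m$, $M$ and $1/(m+M)$. Suppose that $h=ge_j$, where $g$ is a product of reflections $s_i$ with $i\ge j$. Induction on the length of $g$, using \eqref{e:coll}, gives
\begin{equation}\label{e:ideal}
h_i\in(2m_j)(2m_{j+1})\cdots(2m_{i-1})\,\mathcal O\qquad(i\ge j).
\end{equation}

Take $j=1$. Modulo $2m_2$, no collision changes $h_1$. Modulo $2m_1$, we have $h_2\equiv0$, and $s_1$ changes the sign of $h_1$. So $h_1=0$ forces both $2m$ and $2M$ to be units of $\mathcal O$. By symmetry the same conclusion follows from the other half of (R1).

In (R2), conservation of momentum and energy gives $c_2=2m_j/M_*$, where $M_*=m_j+\dots+m_l$. By \eqref{e:ideal} with $i=l$, the product
$$M_*\,(2m_{j+1})\cdots(2m_{l-1})$$
is then a unit.

In either case $2$ is a unit, which proves the criterion involving $\mathbb Z[M,1/(1+M)]$. If $M$ is transcendental, this ring maps onto $\mathbb Z$ by $M\mapsto0$. If $M$ is the golden mean or $\sqrt2$, it consists of algebraic integers. In these cases $2$ is not a unit.

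For a rational ratio, take $m\ne M$ coprime positive integers and $\mathcal O=\mathbb Z[1/(m+M)]$. The integer $mM>1$ is coprime to $m+M$, so it is not a unit. This excludes (R1), and also (R2) with $l\ge j+3$. If $l=j+2$, then $M_*=m+M+m_j$ exceeds $1$ and is coprime to $m+M$, so it is not a unit either.

Finally, each resonance implies one of countably many rational equations in $m_1,\dots,m_N$. We have just shown that all of them fail at $(1,2,1,2,\dots)$. Each therefore defines a proper algebraic set. \qed

\begin{thebibliography}{99}
\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, Fourier's law: a challenge to theorists, in \emph{Mathematical Physics 2000}, Imperial College Press, 2000.
\bibitem{Ca} G. Casati, Energy transport and the Fourier heat law in classical systems, Found. Phys. 16 (1986).
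\bibitem{CP} G. Casati, T. Prosen, Anomalous heat conduction in a di-atomic one-dimensional ideal gas, arXiv:cond-mat/0203331.
\bibitem{CWCB} S. Chen, J. Wang, G. Casati, G. Benenti, Non-integrability and the Fourier heat conduction law, arXiv:1407.0859.
\bibitem{CEHR} N. Cuneo, J.-P. Eckmann, M. Hairer, L. Rey-Bellet, Non-equilibrium steady states for networks of oscillators, Electron. J. Probab. 23 (2018).
\bibitem{Dh} A. Dhar, Heat conduction in a one-dimensional gas of elastically colliding particles of unequal masses, Phys. Rev. Lett. 86 (2001).
\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures, Comm. Math. Phys. 201 (1999).
\bibitem{Ga} G. A. Galperin, Elastic collisions of particles on a line, Russian Math. Surveys 33 (1978).
\bibitem{GHN} P. L. Garrido, P. I. Hurtado, B. Nadrowski, A simple one-dimensional model of heat conduction which obeys Fourier's law, Phys. Rev. Lett. 86 (2001).
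\bibitem{GKI} S. Goldstein, C. Kipnis, N. Ianiro, Stationary states for a mechanical system with stochastic boundary conditions, J. Stat. Phys. 41 (1985).
\bibitem{GNY} P. Grassberger, W. Nadler, L. Yang, Heat conduction and entropy production in a one-dimensional hard-particle gas, Phys. Rev. Lett. 89 (2002).
\bibitem{HM} M. Hairer, J. C. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, in \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.
\bibitem{KY} K. Khanin, T. Yarmola, Ergodic properties of random billiards driven by thermostats, Comm. Math. Phys. 320 (2013).
\bibitem{Le} F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
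\bibitem{MT} S. P. Meyn, R. L. Tweedie, \emph{Markov Chains and Stochastic Stability}, 2nd ed., Cambridge University Press, 2009.
\bibitem{Ro} L. Robbiano, Term orderings on the polynomial ring, in \emph{EUROCAL '85}, Lecture Notes in Comput. Sci. 204, Springer, 1985.
\bibitem{Si} Ya. G. Sinai, Billiard trajectories in a polyhedral angle, Russian Math. Surveys 33 (1978).
\bibitem{Th} H. Thorisson, \emph{Coupling, Stationarity, and Regeneration}, Springer, 2000.
\bibitem{Y} T. Yarmola, Sub-exponential mixing of open systems with particle-disk interactions, arXiv:1302.6083.
\end{thebibliography}
\end{document}
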